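\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[english]{babel}
\usepackage{a4wide}
\usepackage{microtype}
\usepackage{hyperref}
\hypersetup{colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\UT}{\mathrm{UT}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\val}{\mathrm{Val}}
\newcommand{\CSPP}{\textnormal{CSP($P$)}}

\begin{document}

\title{Almost-Linear Sparsifiability of Ternary CSPs is Undecidable}
\author{Claude}
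\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Which Constraint Satisfaction Problems (CSPs) have sparsifiers about as small as
cut sparsifiers? For binary predicates, Filtser and Krauthgamer~[SIDMA'17] and
Butti and \v{Z}ivn\'y~[SIDMA'20] answered this with a simple finite test. For
general predicates, Brakensiek and Guruswami~[STOC'25] reduced the question to
estimating a quantity called non-redundancy.

As our main result, we prove that \emph{no} test exists in arity three. It is
undecidable whether, for a given predicate $P:D^3\to\{0,1\}$, all $n$-variable
instances of $\CSPP$ have multiplicative sparsifiers with $n^{1+o(1)}$ constraints.

The proof ties sparsification to the fundamental group. We show that every
ternary predicate defined by the inequation $xyz\ne1$ in a group of real
unitriangular matrices has sparsifiers of size $n^{1+o(1)}$. On the other hand,
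a null-homotopic empty triangle in a simplicial complex forces size
$\Omega(n^{1+\delta})$ for an associated predicate. We also show that the
exponents of ternary predicates accumulate at $1$ from above, which answers a
question of Brakensiek, Guruswami, Jansen, Lagerkvist and Wahlstr\"om.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A sparsifier of a CSP instance is a small reweighted subset of its constraints
that preserves the value of every assignment up to a factor of
$1\pm\varepsilon$. The model case is that of cuts in graphs, where Bencz\'ur and
Karger~\cite{BK} showed that $O(\varepsilon^{-2}n\log n)$ edges suffice, and
Batson, Spielman and Srivastava~\cite{BSS} removed the logarithm. Kogan and
Krauthgamer~\cite{KK} asked which other predicates behave in this way.

For binary predicates the answer is known. By results of Filtser and
Krauthgamer~\cite{FK} and Butti and \v{Z}ivn\'y~\cite{BZ}, a predicate
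$P:D^2\to\{0,1\}$ requires $\Omega(n^2)$ constraints if its table has a
$2\times2$ submatrix with exactly one $1$, and $O(\varepsilon^{-2}n)$ constraints
suffice otherwise. Pelleg and \v{Z}ivn\'y~\cite{PZ} considered all arities under
the weaker additive guarantee of Bansal, Svensson and Trevisan~\cite{BST}, and
found that every predicate is then sparsifiable.

For the multiplicative guarantee, Khanna, Putterman and Sudan~\cite{KPS} gave
near-linear sparsifiers for predicates defined by inequations over Abelian
groups, and classified the Boolean ternary predicates. Brakensiek and
Guruswami~\cite{BG} then showed that, for every predicate, the optimal size is
the \emph{non-redundancy} up to polylogarithmic factors (cf.\
Theorem~\ref{thm:BG}). This is the largest size of an instance in which each
constraint is the only one satisfied by some assignment.

\paragraph{Motivation}
The theorem of~\cite{BG} does not say how to read the non-redundancy off the
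table of a predicate. The predicates of greatest interest are those for which
it is close to linear, and identifying them has driven much of the work in the
area~\cite{Rich,Shrink}. Our aim is to find out whether the classification of
binary predicates can be continued to higher arities.

\subsection{Contributions}

\paragraph{Undecidability}
Our main result, Theorem~\ref{thm:main} in Section~\ref{sec:undecidable}, shows
that it cannot. From a Turing machine $M$ we compute a ternary predicate. If $M$
rejects, then all instances have sparsifiers of size $n^{1+o(1)}\varepsilon^{-2}$.
If $M$ accepts, then some instances require $\Omega(n^{1+\delta})$ constraints,
where $\delta>0$ depends on $M$. Hence almost-linear sparsifiability is
undecidable. By~\cite{BZ}, three is the least arity for which this can happen.

\paragraph{Sparsifiable predicates}
The main technical step is a new upper bound, Theorem~\ref{thm:upper} in
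Section~\ref{sec:upper}. It applies to every predicate of the form
$\rho_1(x)\rho_2(y)\rho_3(z)\ne I$, where the $\rho_i$ take values in a group of
real unitriangular matrices. We view an instance as a two-dimensional complex.
We show that, after splitting its vertices at a small cost, \emph{every} such
complex falls into components of very small first Betti number
(Proposition~\ref{prp:split}). A dimension count on each component then gives
the bound.

\paragraph{Non-sparsifiable predicates}
In Section~\ref{sec:lower} we associate a ternary predicate $P_Y$ with each
simplicial complex $Y$. If some empty triangle of $Y$ is null-homotopic, then
$P_Y$ requires polynomially more than $n$ constraints (Theorem~\ref{thm:lower}).
If all empty triangles survive in a unitriangular representation of $\pi_1(Y)$,
then our upper bound applies. No algorithm separates these two cases. In
Section~\ref{sec:gap} we use the same predicates to show that ternary exponents
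can exceed $1$ by an arbitrarily small amount, as asked in~\cite{Rich}.

\paragraph{Comparison to previous work}
The closest work is that of Brakensiek, Guruswami, Jansen, Lagerkvist and
Wahlstr\"om~\cite{Rich}. They show that every rational number $s\ge1$ is the
non-redundancy exponent of a predicate whose arity depends on $s$. They also
show that certain ternary predicates, with exponents near $2$, encode the
extremal problem for graphs of large girth. We know of no published
undecidability result for sparsification.

The standard route to a linear upper bound is an Abelian or Mal'tsev
embedding~\cite{LW,CJP,Rich}. Our dimension count is a form of the polynomial
method used in~\cite{LW,CJP}. Applied directly, that method gives an exponent
that grows with the size of the matrices. Proposition~\ref{prp:split} is what
brings the exponent down to $1$.

Several other ideas are borrowed. Bounding cohomology through the expansion of
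links is Garland's method~\cite{Garland}. His vanishing criterion needs a large
spectral gap, whereas we have only a small one and settle for a bound on the
dimension. That small-set expansion limits the dimension of eigenspaces is an
idea of Arora, Barak and Steurer~\cite{ABS}, and the link between entropy
inequalities and hypercontractivity goes back to Ahlswede and G\'acs~\cite{AG}.
Our hard instances are coset complexes of the kind studied by Kaufman and
Oppenheim~\cite{KO}. The group-theoretic inseparability that we need is a variant
of results of Kharlampovich~\cite{Kh} and of Gurevich and Lewis~\cite{GL}. We
prove it using Post's rewriting systems~\cite{Post} and matrix relations in the
style of Abels~\cite{Abels}.

\paragraph{Related work}
Non-redundancy was introduced in the context of learning constraints~\cite{BCK}.
Recent papers study it for Boolean predicates of small arity~\cite{BGP,SV}, give
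super-linear lower bounds~\cite{Shrink}, and give upper bounds through locally
decodable codes~\cite{LDC}.

\section{Preliminaries}
\label{sec:prelims}

An instance of $\CSPP$, for $P:D^k\to\{0,1\}$ with $D$ finite, is an unweighted
directed hypergraph $G=(V,E)$ with $E\subseteq V^k$. We write $n=|V|$. The value
of an assignment $a:V\to D$ is $\val_{G,P}(a)=\sum_{e\in E}P(a(e))$.

\begin{definition}
An \emph{$\varepsilon$-sparsifier} of $G$ is a function $w:E\to\R_{\ge0}$ such that
\[\sum_{e\in E}w(e)P(a(e))\in(1\pm\varepsilon)\val_{G,P}(a)\]
for every assignment $a$. Its size is the size of its support. We call $\CSPP$
\emph{almost-linearly sparsifiable} if, for every $\eta>0$, all instances have
$\varepsilon$-sparsifiers of size $O_{P,\eta}(n^{1+\eta}\varepsilon^{-2})$ for all
$0<\varepsilon<1$.
\end{definition}

\begin{definition}
An instance $G$ is \emph{non-redundant} if every $e\in E$ has a \emph{witness}:
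an assignment $a$ with $P(a(e))=1$ and $P(a(e'))=0$ for all $e'\ne e$. We denote
by $N_P(n)$ the largest number of hyperedges in a non-redundant instance on $n$
vertices.
\end{definition}

In the notation of~\cite{BG}, $N_P(n)$ is $\mathrm{NRD}(P^{-1}(0),n)$. A
sparsifier of a non-redundant instance must keep every hyperedge. Conversely,
the following holds.

\begin{theorem}[Brakensiek and Guruswami~\cite{BG}]
\label{thm:BG}
Let $P$ be a non-constant predicate of arity $k$, and let $0<\varepsilon<1$. Every
instance of $\CSPP$ has an $\varepsilon$-sparsifier of size
$O(N_P(n)(k\log n)^6\varepsilon^{-2})$.
\end{theorem}

Thus $\CSPP$ is almost-linearly sparsifiable if and only if
$N_P(n)\le n^{1+o(1)}$. From now on $k=3$, and indices from $\{1,2,3\}$ are read
modulo $3$. It will be convenient to describe a hypergraph by three partitions
of its hyperedges.

\begin{definition}
A \emph{system} is a non-empty finite set $E$ of hyperedges with three partitions
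$\pi_1,\pi_2,\pi_3$. The parts of $\pi_i$ are the \emph{$i$-vertices}, and the
degree of a vertex is its size. For $S\subseteq\{1,2,3\}$, let $\pi_S$ be the
finest common coarsening of the $\pi_i$ with $i\in S$. The parts of $\pi_{12}$,
$\pi_{23}$ and $\pi_{31}$ are the \emph{links}, and the parts of $\pi_{123}$ are
the \emph{components}. A \emph{splitting} is a system obtained by refining each
$\pi_i$.
\end{definition}

Parts of partitions with different indices count as different objects. A
hypergraph gives a system in which $\pi_i$ groups the hyperedges by their $i$-th
entry; this is its $3$-partite $3$-fold cover, as in~\cite{PZ}. A link of
$\pi_{ij}$ is the edge set of a connected bipartite multigraph on the
$i$-vertices and $j$-vertices that it contains. Each component is itself a
system. A function on $E$ is \emph{$\pi$-measurable} if it is constant on the parts
of $\pi$, and a set is $\pi$-measurable if it is a union of parts.

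\begin{definition}
For a group $\Gamma$, a \emph{$\Gamma$-labelling} is a triple $g=(g_1,g_2,g_3)$
of functions $E\to\Gamma$ such that $g_i$ is $\pi_i$-measurable. Its
\emph{curvature} is the pointwise product $\partial g=g_1g_2g_3$. Given
$\pi_{i,i+1}$-measurable functions $\varphi_{i,i+1}:E\to\Gamma$, the corresponding
\emph{gauge transformation} replaces $g_i$ by
$\varphi_{i-1,i}^{-1}\,g_i\,\varphi_{i,i+1}$.
\end{definition}

A gauge transformation conjugates the curvature. The \emph{skeleton} of a system
is the multigraph whose nodes are the links, and in which each $i$-vertex is an
arc from its link in $\pi_{i-1,i}$ to its link in $\pi_{i,i+1}$. A labelling puts a
group element on each arc. By a gauge transformation, it can be made trivial on
any given spanning forest of the skeleton.

For $\Gamma=(\R,+)$, a labelling $f$ is a \emph{cocycle} if $f_1+f_2+f_3=0$, and a
\emph{coboundary} if it has the form $f_i=\varphi_{i,i+1}-\varphi_{i-1,i}$. The
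\emph{Betti number} $b(E)$ is the dimension of the space of cocycles modulo
coboundaries.

Expectations, entropies and norms $\|\cdot\|_u$ refer to the uniform probability
measure $\mu$ on $E$. A subscript $K$ indicates the uniform probability measure
on a subset $K$. We write $H(\pi)$ for the entropy of a partition and $H(A)$ for
the entropy of the indicator of a set, both in nats. The binary entropy function
$h$ satisfies
\begin{equation}
\label{eq:h}
p\ln(1/p)\le h(p)\le p\ln(\eu/p)\qquad\text{and}\qquad h(p)\le2\sqrt{p(1-p)}.
\end{equation}

\section{Sparsification of Unipotent Predicates}
\label{sec:upper}

Let $\UT_d$ be the group of real $d\times d$ upper triangular matrices with ones
on the diagonal.

\begin{definition}
A predicate $P:D^3\to\{0,1\}$ is \emph{unipotent} if there are $d$ and maps
$\rho_1,\rho_2,\rho_3:D\to\UT_d$ such that $P(x,y,z)=0$ if and only if
$\rho_1(x)\rho_2(y)\rho_3(z)=I$.
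\end{definition}

\begin{theorem}
\label{thm:upper}
Every unipotent predicate $P$ satisfies $N_P(n)\le n^{1+o(1)}$.
\end{theorem}

Call a system \emph{$d$-independent} if for every hyperedge $e$ there is a
$\UT_d$-labelling whose curvature differs from $I$ at $e$ and nowhere else. The
system of a non-redundant instance of a unipotent predicate is $d$-independent:
compose the witnesses with the $\rho_i$. Splittings and components inherit this
property. We first bound such systems in terms of their Betti number.

\begin{lemma}
\label{lem:poly}
A $d$-independent system with $v$ vertices and Betti number $b$ has at most
$d^2\bigl(v+(d^2b+1)^d\bigr)$ hyperedges.
\end{lemma}

\begin{proof}
Fix a spanning forest of the skeleton. We may assume that the labelling $g^e$
given for each $e$ is trivial on it. Let $\mathcal F$ be the space of real
labellings that vanish on the forest. Every cocycle differs by a coboundary from
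exactly one element of $\mathcal F$, so the kernel of $\partial$ on $\mathcal F$
has dimension $b$. Choose a linear map $\lambda:\mathcal F\to\R^b$ that is
injective on this kernel. Then every $f\in\mathcal F$ is a fixed linear function
of the pair $(\lambda f,\partial f)$.

For each $e$, choose a position $(r,s)$ with $r<s$ at which $\partial g^e(e)$ is
non-zero, with $s-r$ minimal. Fix a position $(r,s)$ that is chosen by a set $E'$
of at least $|E|/d^2$ hyperedges. Let $e\in E'$. For $r\le p<q\le s$, let
$f^{pq}\in\mathcal F$ consist of the $(p,q)$ entries of $g^e$. The $(p,q)$ entry
of $\partial g^e$ is
\[\partial f^{pq}+Q^{pq},\]
where each value of $Q^{pq}$ is a sum of products of two or three values of
labellings $f^{p'q'}$ with $p\le p'<q'\le q$, and the lengths $q'-p'$ in each
product add up to $q-p$. If $(p,q)\ne(r,s)$, this entry vanishes on all of $E$,
so $\partial f^{pq}=-Q^{pq}$.

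Let $y$ list the at most $d^2b$ coordinates of all the $\lambda f^{pq}$. By
induction on $q-p$, for $(p,q)\ne(r,s)$ every value of $f^{pq}$ is a polynomial
in $y$ of degree at most $q-p$, with coefficients that do not depend on $e$.
Therefore $Q^{rs}\in\R^E$ is a fixed polynomial function of $y$ of degree at most
$d$. It lies in a fixed subspace of dimension at most $(d^2b+1)^d$. Also,
$\partial f^{rs}$ lies in the image of $\partial$, which has dimension at most
$v$. Their sum is a non-zero multiple of the indicator of $e$. These indicators
are linearly independent, so $|E'|\le v+(d^2b+1)^d$.
\end{proof}

The heart of the proof of Theorem~\ref{thm:upper} is the following statement,
which holds for arbitrary systems.

\begin{proposition}
\label{prp:split}
For all $\beta,\gamma\in(0,1)$ there is $C$ with the following property. Every
system $(E,\pi_1,\pi_2,\pi_3)$ with $m$ hyperedges has a splitting
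$(E,\pi'_1,\pi'_2,\pi'_3)$ such that
\begin{equation}
\label{eq:cost}
\sum_{i=1}^3H(\pi'_i\mid\pi_i)\le4\beta\ln m,
\end{equation}
and every component $K$ of the splitting satisfies $b(K)\le C|K|^\gamma$.
\end{proposition}

Call a system \emph{$\beta$-expanding} if, for every $S\subseteq\{1,2,3\}$ with
$|S|\ge2$, every part $K$ of $\pi_S$, and every $A\subseteq K$,
\begin{equation}
\label{eq:expanding}
\sum_{i\in S}H_K(A\mid\pi_i)\ge\beta H_K(A).
\end{equation}
The components of a $\beta$-expanding system are $\beta$-expanding.

\begin{lemma}
\label{lem:exists}
Every system has a $\beta$-expanding splitting that satisfies~\eqref{eq:cost}.
\end{lemma}

\begin{proof}
Among the finitely many splittings, take one that minimises
\[\Psi=\sum_{i=1}^3H(\pi'_i)-\beta\sum_{|S|\ge2}H(\pi'_S).\]
The second sum has four terms, each between $0$ and $\ln m$. Comparing with the
original system gives~\eqref{eq:cost}.

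Let $K$ be a part of $\pi'_S$, and let $A\subseteq K$. Refine $\pi'_i$ by
$\{A,E\setminus A\}$ for each $i\in S$. This increases $H(\pi'_i)$ by
$\mu(K)H_K(A\mid\pi'_i)$. The set $A$ becomes measurable for the new $\pi'_S$, so
$H(\pi'_S)$ increases by at least $\mu(K)H_K(A)$. No other term of the second sum
decreases. Since $\Psi$ cannot decrease, \eqref{eq:expanding} follows.
\end{proof}

In the next three lemmas, the system is $\beta$-expanding and has a single
component, and $\{i,j,l\}=\{1,2,3\}$. The letter $C$ denotes constants that
depend only on $\beta$ and on the exponents involved.

\begin{lemma}
\label{lem:smooth}
For every $1<t<\infty$ there is $1<t'<t$, depending only on $\beta$ and $t$, such that:
\begin{enumerate}
\item[(a)] $\|\Ex[g\mid\pi_i]\|_{t,K}\le C\|g\|_{t',K}$ for every link $K$ of
$\pi_{ij}$ and every $\pi_j$-measurable $g$;
\item[(b)] $\|\Ex[g\mid\pi_{ij}]\|_t\le C\|g\|_{t'}$ for every $\pi_l$-measurable $g$.
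\end{enumerate}
\end{lemma}

\begin{proof}
In case (a), work inside $K$ with $S=\{i,j\}$ and $(\sigma,\tau)=(\pi_j,\pi_i)$.
In case (b), work in $E$ with $S=\{1,2,3\}$ and $(\sigma,\tau)=(\pi_l,\pi_{ij})$.
Write $\mu$ for the measure in either case.

Let $X$ be a $\sigma$-measurable set and $Y$ a $\tau$-measurable set. Put
$A=X\cap Y$, $a=\mu(A)$ and $\nu=\max(\mu(X),\mu(Y))$, and suppose that $a>0$.
For each $s\in S$, one of $X,Y$ is $\pi_s$-measurable. If its measure is $\nu'$,
then by~\eqref{eq:h},
\[H(A\mid\pi_s)\le\nu'h(a/\nu')\le a\ln(\eu\nu/a).\]
Now~\eqref{eq:expanding} gives $3\ln(\eu\nu/a)\ge\beta\ln(1/a)$. Hence
$a\le\eu^2\nu^{1+c}$, where $c=\beta/(3-\beta)$.

Put $\theta=1/t$. Choose $\eta>0$ so small that $(1+c)(\theta-\eta)\ge\theta+\eta$
and $(1+c)(1-\theta-\eta)\ge1-\theta+\eta$. We claim that
\begin{equation}
\label{eq:sets}
\mu(X\cap Y)\le\eu^2\mu(X)^{\theta+\eta}\mu(Y)^{1-\theta+\eta}.
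\end{equation}
If $\mu(X)\le\mu(Y)$, take the weighted geometric mean of the bounds $a\le\mu(X)$
and $a\le\eu^2\mu(Y)^{1+c}$, with weight $\theta+\eta$ on the first. Otherwise use
$a\le\mu(Y)$ and $a\le\eu^2\mu(X)^{1+c}$, with weight $1-\theta+\eta$ on the first.

Define $t'$ and $t^*$ by $1/t'=\theta+\eta/2$ and $1/t^*=1-\theta$. Let $g$ be
$\sigma$-measurable and $g^*$ be $\tau$-measurable, with
$\|g\|_{t'}=\|g^*\|_{t^*}=1$. Apply~\eqref{eq:sets} to their level sets. By
Markov's inequality,
\[\Ex|gg^*|\le\eu^2\int_0^\infty\min(1,x^{-t'})^{\theta+\eta}\,dx
\int_0^\infty\min(1,y^{-t^*})^{1-\theta+\eta}\,dy.\]
Both integrals converge, and the lemma follows by duality.
\end{proof}

Call a cocycle \emph{harmonic} if it is orthogonal to all coboundaries under the
inner product $\sum_s\Ex[f_sf'_s]$. The harmonic cocycles form a space of
dimension $b(E)$. Orthogonality to the coboundary of the indicator of a link $K$
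of $\pi_{ij}$ says that $\Ex_K[f_i-f_j]=0$.

\begin{lemma}
\label{lem:poincare}
Let $1<u<\infty$. For every harmonic cocycle $f$ and every link $K$ of
$\pi_{ij}$, we have $\|f_j\|_{u,K}\le C\|f_l\|_{u,K}$.
\end{lemma}

\begin{proof}
View $K$ as a bipartite multigraph. Let $\vol$ be the distribution of a random
end of a random edge. For a set $U$ of vertices, let $a$ be the fraction of edges
with both ends in $U$, and $p$ the fraction with exactly one end in $U$. Thus
$\vol(U)=a+p/2$. Suppose that $\vol(U)\le1/2$, and let $A$ be the set of edges
with both ends in $U$. Let $p_i\le p$ be the fraction of edges whose only end in
$U$ is the $i$-vertex. By~\eqref{eq:h},
\[H_K(A\mid\pi_i)\le(a+p_i)\,h\!\left(\frac{a}{a+p_i}\right)\le2\sqrt{ap},\]
and similarly for $j$. As $a\le1/2$, \eqref{eq:expanding} gives
$\beta a\ln2\le4\sqrt{ap}$. Hence
\begin{equation}
\label{eq:edge}
\vol(U)\le Cp\qquad\text{whenever }\vol(U)\le1/2.
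\end{equation}

Let $g$ equal $f_i$ on the $i$-vertices and $-f_j$ on the $j$-vertices. Since $f$
is harmonic, $g$ has mean zero under $\vol$. Since $f$ is a cocycle,
$|g(x)-g(y)|=|f_l(e)|$ for each edge $e=xy$. Let $M$ be a median of $g$, and put
$\psi=\max(g-M,0)$. Integrating~\eqref{eq:edge} over the level sets of $\psi^u$
and using H\"older's inequality, we get
\begin{align*}
\Ex_\vol[\psi^u]&\le C\,\Ex_K|\psi(x)^u-\psi(y)^u|\\
&\le Cu\,\Ex_K\bigl[|f_l|\max(\psi(x),\psi(y))^{u-1}\bigr]\\
&\le Cu\,\|f_l\|_{u,K}\bigl(2\Ex_\vol[\psi^u]\bigr)^{1-1/u}.
\end{align*}
The same holds for $\max(M-g,0)$. So $\|g-M\|_{u,\vol}\le C\|f_l\|_{u,K}$.
Finally, $|M|\le\|g-M\|_{u,\vol}$ because $g$ has mean zero. This bounds
$\|g\|_{u,\vol}$, and hence $\|f_j\|_{u,K}$.
\end{proof}

\begin{lemma}
\label{lem:betti}
For every $2<t<\infty$, we have $b(E)\le C|E|^{2/t}$.
\end{lemma}

\begin{proof}
Let $f$ be a harmonic cocycle, and put $F=(f_1^2+f_2^2+f_3^2)^{1/2}$. Let $u<t$ be
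the exponent that Lemma~\ref{lem:smooth} assigns to $t$, and let $v<t/u$ be the
one that it assigns to $t/u$. On every link $K$ of $\pi_{ij}$,
Lemmas~\ref{lem:smooth}(a) and~\ref{lem:poincare} give
\[\|\Ex[f_j\mid\pi_i]\|_{t,K}\le C\|f_j\|_{u,K}\le C\|f_l\|_{u,K}.\]
Take $t$-th powers, average over the links in proportion to their sizes, and
apply Lemma~\ref{lem:smooth}(b) to $|f_l|^u$. We obtain
\[\|\Ex[f_j\mid\pi_i]\|_t\le C\,\bigl\|\Ex[\,|f_l|^u\mid\pi_{ij}]\bigr\|_{t/u}^{1/u}
\le C\,\bigl\||f_l|^u\bigr\|_v^{1/u}=C\|f_l\|_{uv}.\]
Since $f_i=-\Ex[f_j\mid\pi_i]-\Ex[f_l\mid\pi_i]$, it follows that
$\|F\|_t\le C\|F\|_s$ for $s=\max(uv,2)<t$. By H\"older's inequality,
$\|F\|_s\le\|F\|_2^\lambda\|F\|_t^{1-\lambda}$ for some $\lambda>0$ that depends
only on $s$ and $t$. Hence $\|F\|_t\le C\|F\|_2$, and so
\begin{equation}
\label{eq:flat}
\|F\|_\infty\le|E|^{1/t}\|F\|_t\le C|E|^{1/t}\|F\|_2.
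\end{equation}

Let $f^1,\dots,f^b$ be an orthonormal basis of the harmonic cocycles. By
averaging, there are $i$ and $e$ such that $\kappa=\sum_rf^r_i(e)^2\ge b/3$. The
cocycle $f=\sum_rf^r_i(e)f^r$ has $f_i(e)=\kappa$ and $\|F\|_2=\sqrt\kappa$.
By~\eqref{eq:flat}, $\kappa\le C|E|^{2/t}$.
\end{proof}

Lemma~\ref{lem:exists}, together with Lemma~\ref{lem:betti} for $t=2/\gamma$,
proves Proposition~\ref{prp:split}.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Take a non-redundant instance with $n$ vertices and $2\le m\le n^3$ hyperedges.
Its system is $d$-independent. Put $\eta=1/(32d^2)$, and apply
Proposition~\ref{prp:split} with arbitrary $\beta,\gamma\in(0,1)$. Let
$\deg_i(e)$ and $\deg'_i(e)$ be the degrees of the $i$-vertex of $e$ before and
after the splitting.

For each $i$, at most $\eta m$ hyperedges have $\deg_i(e)<\eta m/n$. The
non-negative quantity $\sum_i\ln(\deg_i(e)/\deg'_i(e))$ has mean
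$\sum_iH(\pi'_i\mid\pi_i)\le4\beta\ln m$. So it exceeds $(4\beta/\eta)\ln m$ for at
most $\eta m$ hyperedges. Therefore all but at most $4\eta m$ hyperedges are
\emph{good}, in the sense that
\[\min_i\deg'_i(e)\ge\Delta:=\frac{\eta m}{n}\,m^{-4\beta/\eta}.\]
The splitting has $\sum_e\sum_i1/\deg'_i(e)\le3m/\Delta+12\eta m$ vertices. A
component that contains a good hyperedge has size at least $\Delta$, so there are
at most $m/\Delta$ such components. Apply Lemma~\ref{lem:poly} to each of them.
With $B=(d^2Cm^\gamma+1)^d$, we get
\[(1-4\eta)m\le d^2\left(\frac{3m}{\Delta}+12\eta m+\frac{Bm}{\Delta}\right).\]
By the choice of $\eta$, this gives $\Delta\le2d^2(3+B)$. Hence
$m/n=O(m^{4\beta/\eta+d\gamma})$. Since $m\le n^3$, and $\beta$ and $\gamma$ can be
arbitrarily small, the theorem follows.
\end{proof}

\section{Sparsification of Triangle Predicates}
\label{sec:lower}

Let $Y$ be a finite connected simplicial complex of dimension at most two. An
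\emph{arc} of $Y$ is an ordered pair $(a,b)$ of vertices that are equal or
adjacent. An \emph{empty triangle} is a set of three pairwise adjacent vertices
that do not span a face. We regard it as a loop in $Y$.

\begin{definition}
Let $D$ be the set of arcs of $Y$. Three arcs $(a_1,b_1),(a_2,b_2),(a_3,b_3)$
\emph{close up} if $b_i=a_{i+1}$ for all $i$. The \emph{triangle predicate}
$P_Y:D^3\to\{0,1\}$ is $0$ if the three arcs close up and $\{a_1,a_2,a_3\}$ is a
simplex of $Y$, and is $1$ otherwise.
\end{definition}

Thus $P_Y=1$ if the arcs fail to close up, or if they close up to an empty
triangle. The first case is detected by linear equations. Identify the vertices
of $Y$ with distinct real numbers, and put
\begin{equation}
\label{eq:theta}
\theta_1(a,b)=(-a,b,0),\qquad\theta_2(a,b)=(0,-a,b),\qquad\theta_3(a,b)=(b,0,-a).
\end{equation}
Then three arcs close up if and only if $\sum_i\theta_i(a_i,b_i)=0$.

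\begin{proposition}
\label{prp:unipotent}
Suppose that some homomorphism $\rho:\pi_1(Y)\to\UT_d$ is non-trivial on every
empty triangle. Then $P_Y$ is unipotent.
\end{proposition}

\begin{proof}
Fix a spanning tree of $Y$. Each arc $x$ then defines an element
$[x]\in\pi_1(Y)$. For three arcs that close up, the product of these elements is
trivial if they lie in a simplex. Otherwise it is conjugate to the class of an
empty triangle. So the maps $\rho_i(x)=(\rho([x]),\theta_i(x))$ define $P_Y$. They
take values in $\UT_d\times\R^3$, which embeds block-diagonally in $\UT_{d+6}$.
\end{proof}

\begin{example}
Remove one face from a triangulated torus that has no empty triangles. The
fundamental group of the resulting complex $Y$ is free on two generators, and the
only empty triangle is their commutator. It is trivial in every Abelian quotient
but non-trivial in $\UT_3$. Hence $N_{P_Y}(n)\le n^{1+o(1)}$.
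\end{example}

We now turn to the opposite case.

\begin{theorem}
\label{thm:lower}
If some empty triangle of $Y$ is null-homotopic, then
$N_{P_Y}(n)=\Omega(n^{1+\delta})$ for some $\delta>0$.
\end{theorem}

We first draw the null-homotopy on a grid. Let $\mathbb T$ be the tiling of the
plane by equilateral triangles of side $1$, with one tile $\tau_0$ centred at the
origin.

\begin{lemma}
\label{lem:plane}
Let $\{a,b,c\}$ be a null-homotopic empty triangle. There is a map $\phi$ from the
vertices of $\mathbb T$ to those of $Y$ that is constant outside a finite set,
maps $\tau_0$ onto $\{a,b,c\}$, and maps every other tile onto a simplex.
\end{lemma}

\begin{proof}
Define a continuous map $f:\R^2\setminus\{0\}\to Y$ as follows. For $|x|\le2$, the
point $f(x)$ depends only on the direction of $x$. It runs around the loop $abc$
at constant speed, passing through $a,b,c$ in the directions of the vertices of
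$\tau_0$. For $2\le|x|\le3$, use a homotopy that contracts this loop to a vertex.
For $|x|\ge3$, let $f$ be constant. By uniform continuity there is $0<\zeta<1$
such that the barycentric coordinates of $f(x)$ and $f(x')$ differ by less than
$1/3$ whenever $|x|,|x'|\ge1$ and $|x-x'|\le\zeta$. Let $\phi(v)$ be a vertex of
$Y$ with the largest barycentric coordinate in $f(\zeta v)$. This coordinate is
at least $1/3$.

Consider a tile $v_1v_2v_3$. If all $|\zeta v_i|\ge1$, then each $\phi(v_i)$ has a
positive coordinate in $f(\zeta v_1)$. So the tile is mapped onto a simplex.

Otherwise all $|\zeta v_i|\le2$. Then $\phi(v_i)\in\{a,b,c\}$ names a closed
$120^\circ$ sector that contains $v_i$, where the three sectors are centred on the
vertices of $\tau_0$. Thus $\tau_0$ is mapped onto $\{a,b,c\}$. A tile that shares
a side with $\tau_0$ has its third vertex on the boundary between the sectors of
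the other two. Every remaining tile subtends less than $120^\circ$ at the origin,
and so cannot meet all three sectors. In both cases the image is a proper subset
of $\{a,b,c\}$, which is a simplex.
\end{proof}

We transfer this map to a hypergraph of large degree using the affine Bruhat
decomposition, which we now recall. Colour the vertices of $\mathbb T$ by
$1,2,3$ so that each tile has all three colours. The side of a tile opposite to
colour $i$ has \emph{type} $i$. Let $W$ be the group generated by the reflections
$s_1,s_2,s_3$ in the sides of $\tau_0$. It acts simply transitively on the tiles,
and the tiles $w\tau_0$ and $ws_i\tau_0$ share their side of type $i$.

Let $q$ be a prime. Consider the field $\F_q((\xi^{-1}))$ of Laurent series, where
the degree of a series is its largest exponent of $\xi$. Let $B$ be the group of
matrices in $\SL_3(\F_q((\xi^{-1})))$ whose entries have degree at most $0$, and
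negative degree above the diagonal. With $E_{rs}$ denoting the matrix units,
represent $s_1,s_2,s_3$ by
\[E_{12}-E_{21}+E_{33},\qquad E_{11}+E_{23}-E_{32},\qquad
\xi E_{31}-\xi^{-1}E_{13}+E_{22}.\]
By the theorem of Iwahori and Matsumoto~\cite{IM},
\begin{equation}
\label{eq:bruhat}
\SL_3(\F_q((\xi^{-1})))=\bigsqcup_{w\in W}BwB,\qquad
BwB\cdot Bs_iB\subseteq BwB\cup Bws_iB.
\end{equation}
Write $w(g)$ for the element of $W$ with $g\in Bw(g)B$.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Take $\phi$ from Lemma~\ref{lem:plane}. For $w\in W$, let $v_i$ be the vertex of
colour $i$ of $w\tau_0$, and put
\[\chi(w)=\bigl((\phi(v_2),\phi(v_3)),\ (\phi(v_3),\phi(v_1)),\
(\phi(v_1),\phi(v_2))\bigr)\in D^3.\]
Then $P_Y(\chi(w))=1$ only for $w=1$. The triples $\chi(w)$ and $\chi(ws_i)$ agree
in coordinate $i$. There is an $L$ such that $\chi(w)$ equals a fixed triple
$\chi_\infty$, with $P_Y(\chi_\infty)=0$, unless $w$ is a product of at most $L$
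generators. Put $\ell=L+2$. None of this depends on $q$.

Let $\Gamma$ be the group of matrices in $\SL_3(\F_q[\xi])$ that are upper
unitriangular modulo $\xi$. Then $\Gamma\cap B=\{I\}$. The group $\Gamma$ contains
the subgroups
\[U_1=I+\F_qE_{12},\qquad U_2=I+\F_qE_{23},\qquad U_3=I+\F_q\xi E_{31}.\]
The Bruhat decomposition of $\SL_2$ gives $U_i\subseteq B\cup Bs_iB$. So
by~\eqref{eq:bruhat},
\begin{equation}
\label{eq:star}
w(gu)\in\{w(g),w(g)s_i\}\qquad\text{for all }g\in\Gamma,\ u\in U_i.
\end{equation}
Let $\bar\Gamma$ be the reduction of $\Gamma$ modulo $\xi^\ell$. It has at most
$q^{9\ell}$ elements, and the $U_i$ embed in it with trivial pairwise
intersections. Let $G_q$ be the hypergraph whose vertices are the left cosets of
$U_1,U_2,U_3$ in $\bar\Gamma$, with one hyperedge
$(\bar gU_1,\bar gU_2,\bar gU_3)$ for each $\bar g\in\bar\Gamma$. It has
$|\bar\Gamma|$ hyperedges and $3|\bar\Gamma|/q$ vertices.

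We construct a witness for the hyperedge $\bar g=I$. If $\bar g$ has a lift
$g\in\Gamma$ with all entries of degree less than $\ell$, then this lift is
unique, and we put $\bar\chi(\bar g)=\chi(w(g))$. Otherwise we put
$\bar\chi(\bar g)=\chi_\infty$.

We claim that coordinate $i$ of $\bar\chi$ is constant on each coset of $U_i$.
This is clear if $\bar\chi=\chi_\infty$ on the coset. So let
$\bar\chi(\bar g)\ne\chi_\infty$. Then $w(g)$ is a product of at most $L$
generators. The entries of $B$ have degree at most $0$, and those of the
generators have degree at most $1$. Hence the entries of $g$ have degree at most
$L$. For $u\in U_i$, the entries of $gu$ have degree at most $L+1<\ell$. Therefore
$\bar\chi(\bar gu)=\chi(w(gu))$, and the claim follows from~\eqref{eq:star}.

By the claim, $\bar\chi$ comes from an assignment to the vertices of $G_q$. The
hyperedge $\bar g$ has value $1$ exactly when it has a lift $g$ as above with
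$w(g)=1$. Since $\Gamma\cap B=\{I\}$, this means $\bar g=I$. Left multiplication by
$\bar\Gamma$ preserves $G_q$ and is transitive on its hyperedges, so $G_q$ is
non-redundant.

Given a large $n$, choose a prime $q$ between $\frac12(n/3)^{1/(9\ell)}$ and
$(n/3)^{1/(9\ell)}$. Take as many disjoint copies of $G_q$ as fit on $n$ vertices;
they cover at least $n/2$ vertices. Their union is non-redundant, because a
witness extends to the other copies by $\chi_\infty$. It has at least $nq/6$
hyperedges, so we can take $\delta=1/(9\ell)$.
\end{proof}

\section{Undecidability of Sparsification}
\label{sec:undecidable}

We consider deterministic Turing machines started on the empty input. A machine
may accept, reject, or run forever. It is a standard fact that the accepting and
the rejecting machines are recursively inseparable: no decidable set contains
all of the former and none of the latter.

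\begin{theorem}[\textbf{Main}]
\label{thm:main}
There is an algorithm that, given a Turing machine $M$, outputs a finite domain
$D$ and a predicate $P:D^3\to\{0,1\}$ such that:
\begin{enumerate}
\item[(i)] if $M$ rejects, then $N_P(n)\le n^{1+o(1)}$;
\item[(ii)] if $M$ accepts, then $N_P(n)=\Omega(n^{1+\delta})$ for some $\delta>0$.
\end{enumerate}
Consequently, it is undecidable whether $\CSPP$ is almost-linearly sparsifiable
for a given ternary predicate $P$.
\end{theorem}

We pass from machines to rings, then to groups, and then to complexes. We write
$\Z\langle\Lambda\rangle$ and $\R\langle\Lambda\rangle$ for the rings of
non-commutative polynomials over an alphabet $\Lambda$.

\begin{lemma}
\label{lem:ring}
From $M$ one can compute a finite alphabet $\Lambda$, a non-empty word $c_0$, and a
finite set $\mathcal R\subseteq\Z\langle\Lambda\rangle$ of polynomials without
constant term, with the following properties. If $M$ accepts, then $c_0$ lies in
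the two-sided ideal of $\Z\langle\Lambda\rangle$ generated by $\mathcal R$. If $M$
rejects, then for some $\ell$ the word $c_0$ is non-zero in the quotient of
$\R\langle\Lambda\rangle$ by $\mathcal R$ and all words of length $\ell$.
\end{lemma}

\begin{proof}
We may assume that $M$ has one tape, infinite to the right, and never moves off
its left end. Write a configuration as the tape contents followed by an end
marker $\dashv$, with the state inserted before the scanned cell. The start
configuration is $c_0=q_0{\dashv}$. The transitions become rewriting rules
$qa\to bq'$ (right moves) and $cqa\to q'cb$ (left moves). We add the rule
$q{\dashv}\to q\square{\dashv}$ for each non-halting state $q$, where $\square$ is
the blank. A word with exactly one state letter can be rewritten in at most one
way, and in no way if that state is halting. No rule shortens a word.

Let $\Lambda$ consist of all these letters and a new letter $\star$, which acts as
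a clock. Let $\mathcal R$ consist of
\[x-\star y\ \text{ for each rule }x\to y,\qquad
\star\sigma-\sigma\star\ \text{ for each }\sigma\in\Lambda,\qquad
\text{and}\quad q_{\mathrm{accept}}.\]
Suppose that $c_0$ reaches a halting configuration $c_T$ after $T$ rewritings.
Then $c_0\equiv\star^Tc_T$ modulo $\mathcal R$. If $M$ accepts, this is $0$.

Suppose that $M$ rejects. Define a linear functional $\lambda$ on
$\R\langle\Lambda\rangle$ as follows. Given a word, let $j$ be its number of
letters $\star$, and let $u$ be the word that remains when they are deleted. The
value of $\lambda$ is $1$ if $u$ has exactly one state letter and rewrites to
$c_T$ in exactly $T-j$ steps. Otherwise it is $0$. Since rewriting is
deterministic and stops at halting states, $\lambda(zrz')=0$ for all
$r\in\mathcal R$ and all words $z,z'$. Since no rule shortens a word, $\lambda$
vanishes on all words of length at least $\ell=T+|c_T|+1$. Finally,
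$\lambda(c_0)=1$.
\end{proof}

\begin{proposition}
\label{prp:group}
From $M$ one can compute a finite presentation of a group $\Gamma_M$ and a word
$w$ in its generators with the following properties. If $M$ accepts, then $w=1$
in $\Gamma_M$. If $M$ rejects, then $\rho(w)\ne I$ for some $d$ and some
homomorphism $\rho:\Gamma_M\to\UT_d$.
\end{proposition}

\begin{proof}
Take $\Lambda$, $c_0$ and $\mathcal R$ from Lemma~\ref{lem:ring}. Let $F$ be the
free group on generators $g_\sigma$, $\sigma\in\Lambda$. We map
$\Z\langle\Lambda\rangle$ to the group ring $\Z[F]$ by $\sigma\mapsto g_\sigma-1$.

The generators of $\Gamma_M$ are $x,y,z$, and $L(g_\sigma),R(g_\sigma)$ for
$\sigma\in\Lambda$. We extend $L$ and $R$ to homomorphisms from $F$. For all
generators $g,g'$ of $F$, we impose the relations
\begin{gather*}
[L(g),R(g')]=[x,R(g)]=[y,L(g)]=[z,R(g)L(g)]=1,\\
z=xyx^{-1}y^{-1},\qquad[z,x]=[z,y]=1.
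\end{gather*}
They then hold for all $g,g'\in F$. So we may define
\[z_g=L(g)zL(g)^{-1}=R(g)^{-1}zR(g).\]
The first expression commutes with $y$ and the second with $x$. Hence $z_g$
commutes with $z$. Conjugating by $L(F)$, we see that all the $z_g$ commute with
each other. Therefore
\[Z\Bigl(\sum_gn_gg\Bigr)=\prod_gz_g^{n_g}\]
defines a homomorphism from the additive group of $\Z[F]$. Conjugation by $L(g')$
sends $z_g$ to $z_{g'g}$, and conjugation by $R(g')^{-1}$ sends it to $z_{gg'}$. We
complete the presentation with the relations $Z(r)=1$ for $r\in\mathcal R$, and we
put $w=Z(c_0)$. The kernel of $Z:\Z[F]\to\Gamma_M$ is a two-sided ideal that
contains $\mathcal R$. So $w=1$ if $M$ accepts.

Suppose that $M$ rejects. Let $A$ be the finite-dimensional quotient algebra from
Lemma~\ref{lem:ring}, and let $J$ be the nilpotent ideal generated by the letters.
Map $g_\sigma$ to the unit $1+\sigma$ of $A$, and map the generators of $\Gamma_M$
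to $3\times3$ matrices over $A$ by
\begin{gather*}
L(g)\mapsto\mathrm{diag}(g,1,1),\qquad R(g)\mapsto\mathrm{diag}(1,1,g),\\
x\mapsto I+E_{12},\qquad y\mapsto I+E_{23},\qquad z\mapsto I+E_{13}.
\end{gather*}
The commutation relations and $z=xyx^{-1}y^{-1}$ hold for these matrices, and
$Z(r)\mapsto I+rE_{13}$. So this defines a homomorphism, and it sends $w$ to
$I+c_0E_{13}\ne I$. Its image lies in $I+\mathcal N$, where $\mathcal N$ is the
nilpotent algebra of upper triangular matrices with diagonal entries in $J$. The
group $I+\mathcal N$ acts faithfully on the real vector space $A^3$. It is
unitriangular in a basis adapted to the subspaces $\mathcal N^jA^3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\Gamma_M$ and $w$ from Proposition~\ref{prp:group}. Form the presentation
complex of $\Gamma_M$, and attach one extra disc along $w$. Triangulate the
result, and subdivide it barycentrically until some face lies in the interior of
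the extra disc, subdividing at least once. A barycentric subdivision has no empty
triangles. Let $Y$ be obtained by removing this face and keeping its sides. All
of these steps are effective.

The complex $Y$ has exactly one empty triangle. What remains of the extra disc
is an annulus, which deformation retracts to its attaching circle. Hence
$\pi_1(Y)=\Gamma_M$, and the empty triangle is conjugate to $w^{\pm1}$. The
algorithm outputs $P=P_Y$.

If $M$ rejects, then $P$ is unipotent by Propositions~\ref{prp:group}
and~\ref{prp:unipotent}, and Theorem~\ref{thm:upper} gives (i). If $M$ accepts,
then the empty triangle is null-homotopic, and Theorem~\ref{thm:lower} gives (ii).
By Theorem~\ref{thm:BG}, $\CSPP$ is almost-linearly sparsifiable in case (i) and
is not in case (ii). A decision procedure would therefore separate the accepting
machines from the rejecting ones.
\end{proof}

\begin{remark}
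Adding coordinates that the predicate ignores does not change $N_P(n)$. So
Theorem~\ref{thm:main} holds for every fixed arity $k\ge3$. For a fixed arity, the
domain size has to be unbounded, since otherwise there are only finitely many
predicates.
\end{remark}

\begin{remark}
The threshold in Theorem~\ref{thm:main} is $n^{1+o(1)}$. We do not know whether
the bound in Theorem~\ref{thm:upper} can be improved to $n(\log n)^{O(1)}$, or
whether having sparsifiers of that size is also undecidable. We also leave open
the behaviour of $P_Y$ when an empty triangle is non-trivial in $\pi_1(Y)$ but
trivial in every unitriangular representation.
\end{remark}

\section{Exponents Close to One}
\label{sec:gap}

The exponent $\delta$ in Theorem~\ref{thm:lower} shrinks as the null-homotopy
grows. We now show that this is unavoidable. It follows that, in contrast to the
binary case, there is no gap above the exponent $1$ for ternary predicates.

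\begin{theorem}
\label{thm:gap}
For every $\eta>0$ there are a ternary predicate $P$ and $\delta>0$ such that
$N_P(n)=\Omega(n^{1+\delta})$ and $N_P(n)=O(n^{1+\eta})$.
\end{theorem}

\begin{proof}
Fix an integer $L\ge3/\eta$. Subdivide the boundary of a tetrahedron
barycentrically and remove one face. Use enough subdivisions that the resulting
disc $Y$ has a vertex $y$ at distance more than $2L$ from its only empty
triangle. Let $P=P_Y$. The lower bound is Theorem~\ref{thm:lower}.

Deleting $y$ turns $Y$ into an annulus whose first homology is generated by the
empty triangle. So there is an antisymmetric real function $\omega$ on the arcs
whose sum is zero around every face that avoids $y$, and non-zero around the
empty triangle.

Consider the system of a non-redundant instance with $m$ hyperedges. It has at
most $3n$ vertices. Repeatedly delete all hyperedges at a vertex of degree less
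than $m/(3n)$. This leaves a non-empty system in which all degrees are at least
$m/(3n)$. Fix one of its hyperedges. Let $B_r$ be the set of hyperedges reachable
from it in at most $r$ steps, where a step moves to a hyperedge that shares a
vertex. For some $r<L$ we have $|B_{r+1}|\le m^{1/L}|B_r|$. Let $v$ be the number
of vertices that meet $B_r$. All their hyperedges lie in $B_{r+1}$, so
$vm/(3n)\le3|B_{r+1}|$.

Let $e\in B_r$, and take its witness. We find a real labelling whose curvature,
restricted to $B_r$, is non-zero exactly at $e$. If the arcs assigned to $e$ do
not close up, we use a suitable coordinate of~\eqref{eq:theta}. Otherwise $e$ is
mapped to the empty triangle. Then every hyperedge within $s$ steps of $e$ is
mapped within distance $s$ of that triangle, because consecutive hyperedges share
an arc. So no hyperedge of $B_r$ reaches $y$, and we use $\omega$.

These curvatures are linearly independent and lie in a space of dimension at most
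$v$. Hence
\[|B_r|\le v\le\frac{9n}{m}\,m^{1/L}|B_r|.\]
Since $m\le n^3$, we conclude that $m\le9n^{1+3/L}$.
\end{proof}

\end{document}
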